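\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lb}{\underline L}
\newcommand{\Yb}{\underline Y}
\newcommand{\D}{\mathcal D}
\newcommand{\Rad}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{Asymptotic completeness for large spherically symmetric solutions
of a massive Dirac--wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the long-time behavior of spherically symmetric solutions of the
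three-dimensional Dirac--Klein--Gordon system with a massive spinor and a
massless scalar field, with no restriction on the size of the data. The spinor
splits in $L^2$ into a free wave with a long-range phase correction and a bound
part confined to $|x|=o(t)$. The scalar field splits into a self-similar
profile, determined by the radiated spinor, and a Coulomb term controlled by the
bound charge.

The proof has two parts. A Liouville theorem for the massless system yields
regularity bounds that are uniform in time. The asymptotics then follow from
propagation estimates built on the derivative of the potential along outgoing
null rays.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Dirac--Klein--Gordon system couples a spinor $\psi:\R^{1+3}\to\C^4$ to a real
scalar field $\phi$ through a Yukawa interaction. We take the spinor to have mass
one and the scalar field to be massless:
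\begin{equation}\tag{DKG}\label{dkg}
 (-i\gamma^\mu\partial_\mu+1)\psi=\phi\psi,\qquad
 \square\phi=\langle\psi,\gamma^0\psi\rangle,
\end{equation}
where $\square=\partial_t^2-\Delta$, with data
$(\psi,\phi,\partial_t\phi)|_{t=0}=(\psi_0,\phi_0,\phi_1)$.

Borges \cite{Bo} recently proved that small localized solutions of \eqref{dkg}
undergo modified scattering. For spherically symmetric solutions of
\emph{arbitrary size}, we answer the following questions.
\begin{enumerate}[(i)]
\item Can the solution concentrate as time goes on?
\item Is all the charge that escapes with positive speed carried by a modified
free wave?
\item What is the asymptotic shape of the scalar field?
\end{enumerate}
The answers are Theorems \ref{thm:bounds}, \ref{thm:AC} and \ref{thm:wave}. The
second of these is our main result.

\subsection{Previous works on \eqref{dkg}}
We only discuss three space dimensions.

\smallskip\noindent\emph{Small data.}
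The charge $\|\psi\|_{L^2}^2$ is conserved and scaling-critical. Local
well-posedness holds at every higher regularity \cite{DFS}. For other mass
configurations, small solutions scatter linearly \cite{BH,Wa}. For \eqref{dkg},
the scalar field decays only like $t^{-1}$ along timelike rays. It produces a
logarithmic phase, which was identified in \cite{Bo} by adapting the analysis of
the Maxwell--Dirac system in \cite{HIS}. See \cite{IP} for a related
wave--Klein--Gordon model.

\smallskip\noindent\emph{Large data.}
The published results on long-time behavior concern solutions close to a linear
one. Either the source $\langle\psi,\gamma^0\psi\rangle$ nearly vanishes for
algebraic reasons \cite{CG,Ba,CH1}, or only the scalar field is large
\cite{CDLZ}. Conditional scattering criteria are given in \cite{CH2}. Scattering
is not expected in general, since spherically symmetric solitary waves are found
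numerically \cite{CRR}.

\subsection{Main results}
Write $r=|x|$ and $\omega=x/r$, and let $\sigma$ be the vector of Pauli matrices.

\begin{defi}
The data are \emph{admissible} if $\psi_0=(G(r),(\sigma\cdot\omega)H(r))$ with
$G,H$ valued in $\C^2$, the functions $\phi_0,\phi_1$ are radial,
$\psi_0,\nabla\phi_0,\phi_1\in H^k(\R^3)$ for all $k$, and
\[
 |\phi_0|\lesssim\langle r\rangle^{-1},\qquad
 |\partial_r(r\phi_0)|+|r\phi_1|\lesssim\langle r\rangle^{-2}.
\]
\end{defi}

This is the usual spherically symmetric ansatz \cite[Section 4.6]{Th}. Coulomb
tails are allowed and nothing is assumed small. We first obtain bounds that do
not deteriorate in time.

\begin{thm}[Uniform bounds]\label{thm:bounds}
The solution with admissible data is smooth for all $t\ge0$. It satisfies
$|\phi(t,x)|\lesssim\langle r\rangle^{-1}$ and, for every $R>0$,
\[
 \sup_{t\ge0}\Big(\|\psi(t)\|_{H^1(|x|<R)}
 +\|\partial_{t,x}\phi(t)\|_{L^2(|x|<R)}\Big)<\infty .
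\]
\end{thm}

Inside the light cone, set
\[
 \nu=\frac rt,\qquad \Lambda=\sqrt{t^2-r^2},\qquad
 \Theta(t,x)=\sqrt{1-\nu^2}\int_1^t\phi\Big(s,\frac{sx}t\Big)\dd s .
\]

\begin{thm}[Asymptotic completeness]\label{thm:AC}
For every solution with admissible data there are unique spherically symmetric
profiles $\rho_\infty^\pm\in L^2(B(0,1);\C^4)$, extended by zero and satisfying
$(\gamma^0-y_j\gamma^j)\rho^\pm_\infty(y)=\mp\sqrt{1-|y|^2}\,\rho^\pm_\infty(y)$,
such that
\begin{equation}\label{eq:AC}
 \psi(t,x)=t^{-\frac32}\sum_\pm e^{\pm i(\Lambda-\Theta)}\rho_\infty^\pm(x/t)
 +\psi_b(t,x),
\end{equation}
where
\[
 \lim_{t\to\infty}\|\psi_b(t)\|_{L^2(|x|\ge\delta t)}=0
 \quad\text{for every }\delta>0 .
\]
Moreover, the bound charge $\mathcal Q_b=\lim_{t\to\infty}\|\psi_b(t)\|_{L^2}^2$
exists, and
\[
 \|\psi_0\|^2_{L^2}=\|\rho^+_\infty\|_{L^2}^2+\|\rho^-_\infty\|_{L^2}^2
 +\mathcal Q_b .
\]
\end{thm}

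The functions $|\rho_\infty^\pm|$ are radial. We use them to define
\begin{gather*}
 B(\nu)=\nu\sqrt{1-\nu^2}\big(|\rho_\infty^-|^2-|\rho_\infty^+|^2\big)(\nu),\\
 \phi_\infty(\nu)=\frac{\sqrt{1-\nu^2}}{\nu}
 \int_0^1\min\{\artanh\nu,\artanh\nu'\}\,B(\nu')\dd\nu'.
\end{gather*}

\begin{thm}[The wave profile]\label{thm:wave}
There is a bounded function $S:[0,\infty)\to\R$ such that
\[
 \phi(t,x)=\frac{\phi_\infty(\nu)}{\Lambda}+\frac{S(t-r)}r+o(t^{-1})
\]
as $t\to\infty$, locally uniformly in $0<\nu<1$. It satisfies
\[
 \limsup_{s\to\infty}|S(s)|\le\frac{\mathcal Q_b}8,\qquad
 \int_0^T|S'(s)|^2\dd s\lesssim\langle T\rangle^{\frac45}.
\]
\end{thm}

\begin{remark}
Up to the normalization of the profiles, $\phi_\infty$ solves the elliptic
equation on hyperbolic space found in \cite{Bo}. Theorem \ref{thm:wave} gives
\[
 \Theta=\phi_\infty(\nu)\log t
 +\frac{\sqrt{1-\nu^2}}\nu\int_1^tS(s)\frac{\dd s}s+o(\log t).
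\]
Thus, to leading order, the small-data phase persists at any size when
$\mathcal Q_b=0$. In general the bound part adds the phase of a point source. The
mean power $T^{-1}\int_0^T|S'|^2$ radiated by this source tends to zero.
\end{remark}

\begin{remark}
We do not prove that $\psi_b$ approaches a solitary wave, nor that $S$ converges.
Unlike the small-data expansion of \cite{Bo}, \eqref{eq:AC} comes with no rate.
Spherical symmetry is used throughout.
\end{remark}

\subsection{Major difficulties and challenges}
The energy of \eqref{dkg} has no sign, so the only coercive conserved quantity is
the critical one. For this reason we have to prove the uniform bound that is
often assumed in large-data results. Finite speed of propagation does not
localize this problem in time, because massive waves can turn around and return
to the origin much later.

In the region $r\approx t$ the potential is of size $t^{-1}$ with a large
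constant. The bound part emits a wave $S(t-r)/r$, whose gradient need not decay
faster than the wave itself. This is outside the standard hypotheses of
long-range scattering theory. It also makes commutation with Lorentz boosts lose
a full power of $t$.

\subsection{Outline of the proof}\leavevmode

\smallskip\noindent\emph{Bounds from the charge.}
The charge flux alone controls $r\phi$. A monotonicity formula on timelike cones
then bounds the \emph{ingoing} part of the $H^1$ norm away from the origin,
uniformly in time.

\smallskip\noindent\emph{Excluding concentration.}
If Theorem \ref{thm:bounds} failed, rescaling would give a nonzero ancient
solution of the massless system with no incoming radiation. A second limit yields
an eternal solution that radiates no charge. Its energy is monotone, and this
reduces matters to solutions that radiate nothing at all. We show that these
vanish by integrating a high time derivative inwards from infinity.

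\smallskip\noindent\emph{Asymptotics.}
The derivative of $\phi$ along outgoing rays is $O(r^{-5/3})$. Convolution along
these rays therefore almost commutes with the Dirac equation. We use it both to
localize the velocity and to replace the boosts.

\subsection{Related works}
Decompositions into radiation and a weakly localized part go back to Tao
\cite{Ta} for bounded radial solutions of Schr\"odinger equations; see also
Liu--Soffer \cite{LS}.

Our argument by rescaling and rigidity follows the scheme of Kenig--Merle
\cite{KM}. The classification of non-radiating solutions from the outside in is
an idea of Duyckaerts--Kenig--Merle \cite{DKM}. Lemma \ref{lem:ss} is analogous
to the decay of energy in the self-similar region for wave maps \cite{ST}.

Section \ref{sec:scatt} uses the wave operators of Deift--Simon \cite{DS},
propagation estimates in the style of \cite{SS,Gr,DG}, and a position-dependent
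phase as in \cite{Ya}. The way we pass from a weighted bound to a limiting
profile is modeled on testing by wave packets \cite{IT,HIS,Bo}.

\subsection*{Organization of the paper}
Section \ref{sec:not} reduces \eqref{dkg} to one space dimension, and Section
\ref{sec:prelim} contains the a priori estimates. The Liouville theorem is proved
in Section \ref{sec:liou}. Theorems \ref{thm:bounds}, \ref{thm:AC} and
\ref{thm:wave} are proved in Sections \ref{sec:bounds}, \ref{sec:scatt} and
\ref{sec:wave}.

\section{Notation}\label{sec:not}

We use the standard representation, in which
$\gamma^0=\operatorname{diag}(I_2,-I_2)$ and $\gamma^0\gamma^j$ has both
off-diagonal blocks equal to $\sigma^j$. Hermitian products are linear in the
first entry. Set
\[
 \xi=t-r,\quad\eta=t+r,\quad L=\partial_t+\partial_r=2\partial_\eta,\quad
 \Lb=\partial_t-\partial_r=2\partial_\xi .
\]
Lines of constant $\xi$ are \emph{outgoing rays}, and lines of constant $\eta$
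are \emph{ingoing rays}. In the forward cone we write
$\theta=\theta(\nu)=\sqrt{(1-\nu)/(1+\nu)}$, so that $L\Lambda=\theta$ and
$\Lb\Lambda=1/\theta$. Implicit constants may depend on the data.

\subsection{The radial system}
Spinors of the form $(G,(\sigma\cdot\omega)H)$ are preserved by the free Dirac
flow and by multiplication by $\gamma^0$ times a radial function. For such
spinors $\langle\psi,\gamma^0\psi\rangle$ is radial. Hence Picard iteration
produces a smooth symmetric solution on a maximal interval $[0,T_*)$. Write
\[
 \psi=\frac1{2r}\big(u+v,\ (\sigma\cdot\omega)(u-v)\big),\qquad w=r\phi,\qquad
 b=\Re\langle u,v\rangle=r^2\langle\psi,\gamma^0\psi\rangle .
\]
Then $u,v,w$ vanish on the axis $r=0$, and \eqref{dkg} is the case $M=1$ of
\begin{equation}\label{eq:sys}
 Lu=\mu v,\qquad \Lb v=-\bar\mu u,\qquad L\Lb w=\frac br,\qquad
 \mu=\frac1r-im,\quad m=M-\frac wr .
\end{equation}
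The massless case $M=0$ is invariant under the scaling
$(u,v,w)\mapsto(\lambda^{1/2}u,\lambda^{1/2}v,w)(\lambda t,\lambda r)$.

The quantities $Y=Lv+v/r$ and $\Yb=\Lb u-u/r$ satisfy
\begin{gather}
 \Lb Y=\frac{i(Lw-M)}r\,u-m^2v,\qquad
 L\Yb=\frac{i(\Lb w+M)}r\,v-m^2u,\label{eq:Y}\\
 L(rv)=rY,\qquad L(u+v)=Y-imv,\qquad\Lb(u+v)=\Yb-imu.\label{eq:Y2}
\end{gather}
Since $u+v$ and $w$ vanish on the axis,
\begin{equation}\label{eq:axis}
 \Yb=-Y,\qquad\Lb w=-Lw\qquad\text{at }r=0 .
\end{equation}

\subsection{Conserved quantities}
We have $L|u|^2+\Lb|v|^2=0$. Let
\[
 q(t,r)=\int_r^\infty(|u|^2+|v|^2)\dd r',\qquad
 Q=q(t,0)=\frac{\|\psi_0\|_{L^2}^2}{2\pi}.
\]
Then $0\le q\le Q$ and
\begin{equation}\label{eq:flux}
 \partial_\xi q=|u|^2,\qquad\partial_\eta q=-|v|^2 .
\end{equation}
So $u$ is bounded in $L^2$ on every ingoing ray, and $v$ on every outgoing ray.
We call these the \emph{flux bounds}. Also $q(t,r)\le q(t',r-|t-t'|)$ whenever
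$r\ge|t-t'|$.

Let $e_u=\Re\langle i\partial_tu,u\rangle$ and
$e_v=\Re\langle i\partial_tv,v\rangle$. Then
$Le_u+\Lb e_v=-2b\,\partial_tw/r$, which gives the energy identity
\begin{equation}\label{eq:energy}
 L\big(e_u+\tfrac12(\Lb w)^2\big)+\Lb\big(e_v+\tfrac12(Lw)^2\big)=0 .
\end{equation}
For $C^1$ solutions it holds in distributions, as one sees by replacing
$\partial_t$ with a difference quotient.

\section{Preliminaries}\label{sec:prelim}

In this section $(u,v,w)$ is the solution with admissible data on $[0,T_*)$. All
constants are independent of time.

\subsection{A Coulomb bound}

\begin{lemma}\label{lem:wedge}
Let $\Omega$ be a convex subset of the domain contained in a wedge
$\{\xi<\xi_0<\eta\}$. Then
\[
 \iint_\Omega\frac{|u||v|}r\dd\xi\dd\eta\le\pi\osc_\Omega q .
\]
\end{lemma}

\begin{proof}
Let $f=\arctan\sqrt{(\eta-\xi_0)/(\xi_0-\xi)}$. Then $f_\xi,f_\eta>0$ and
$\sqrt{f_\xi f_\eta}=1/(4r)$. By \eqref{eq:flux},
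\[
 \frac{|u||v|}{r}\le2\big(f_\eta|u|^2+f_\xi|v|^2\big)
 =2(f_\eta q_\xi-f_\xi q_\eta).
\]
The level sets of $f$ in $\Omega$ are spacelike segments, and $q$ is monotone on
each of them. Since $0<f<\pi/2$, the coarea formula gives the claim.
\end{proof}

By d'Alembert's formula, $w(\xi,\eta)$ is a bounded free wave plus
$\frac14\iint b/r$ over $\{\xi'<\xi<\eta'<\eta,\ t'\ge0\}$. Hence
\begin{equation}\label{eq:wbound}
 |w|\lesssim1,\qquad|\mu+i|\lesssim r^{-1}.
\end{equation}
We also have
\begin{equation}\label{eq:Lw}
 Lw(t,r)=Lw(0,r+t)+\int_0^t\frac{b(t-s,r+s)}{r+s}\dd s,\qquad
 |Lw(0,r)|\lesssim\langle r\rangle^{-2}.
\end{equation}

\subsection{Ingoing waves}

\begin{prop}\label{prop:ext}
For all $t<T_*$,
\[
 \|Lv(t)\|_{L^2(r\ge1)}+\sup_{r\ge1}\big(|v|+r^{\frac12}|Lw|\big)(t,r)
 \lesssim1 .
\]
\end{prop}

\begin{proof}
Fix $T<T_*$ and let $X=\sup_{t\le T}\|Lv(t)\|_{L^2(r\ge1)}$. Since
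$2\partial_rv=Lv+\bar\mu u$, we have $|v|^2\lesssim1+X$ for $r\ge1$. Integration
along ingoing rays extends this to $r\ge\frac14$. By \eqref{eq:Lw} and the flux
bound,
\begin{equation}\label{eq:Lmu}
 |Lw|\lesssim(1+X)^{\frac12}r^{-\frac12},\qquad
 |L\mu|\lesssim(1+X)^{\frac12}r^{-\frac32}\qquad(r\ge\tfrac14).
\end{equation}
It therefore suffices to bound $X$.

Fix $t_0\le T$. For $t\le t_0$, set $\tau=t_0+1-t$ and $s=r/\tau$. Let
$\alpha(s)$ be smooth and nondecreasing, equal to $0$ for $s\le\frac14$ and to
$1$ for $s\ge\frac12$. Put $c=(1+s)/(1-s)$, and define $\beta(s)$ by
$\beta'=c\alpha'$ and $\beta(0)=0$. Applying $L$ to \eqref{eq:sys} gives
\[
 L|Lu|^2+\Lb|Lv|^2=\mathcal E
 :=2\Re\langle(L\mu)v,Lu\rangle-2\Re\langle(L\bar\mu)u,Lv\rangle .
\]
Now $L\alpha=(1+s)\alpha'/\tau$ and $\Lb\alpha=-(1-s)\alpha'/\tau$, and likewise
for $\beta$. Hence
\begin{multline*}
 \frac{\dd}{\dd t}\int\Big(\alpha(|Lu|^2+|Lv|^2)-\beta(|u|^2+|v|^2)\Big)\dd r\\
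 =\int\frac{\alpha'}\tau\Big[(1+s)(|Lu|^2+|v|^2)-(1-s)(|Lv|^2+c^2|u|^2)\Big]\dd r
 +\int\alpha\mathcal E\dd r .
\end{multline*}
On the support of $\alpha$ we have $iLu=v+O(|v|/\tau)$, so
\[
 |Lu|^2+|v|^2=2L\Re\langle iu,v\rangle-2\Re\langle iu,Lv\rangle+O(|v|^2/\tau).
\]
The bracket therefore equals
\[
 -(1-s)\,|Lv+icu|^2+2(1+s)L\Re\langle iu,v\rangle+O(|v|^2/\tau).
\]
The first term is nonpositive on the support of $\alpha'$. After integrating in
time, and integrating by parts in the second term, the other two contribute
$O(1+\int\tau^{-2}\dd t)=O(1)$. With $I(t)=\int\alpha|Lv|^2\dd r$,
\eqref{eq:Lmu} now gives
\[
 \sup_{t\le t_0}I\lesssim1+(1+X)^{\frac12}
 \int_0^{t_0}\tau^{-\frac32}\big(1+I^{\frac12}\big)\dd t .
\]
Thus $I(t_0)\lesssim1+X$. Taking the supremum over $t_0$ yields
$X^2\lesssim1+X$.
\end{proof}

\subsection{Estimates near the axis}

\begin{lemma}\label{lem:axis}
Let $N\ge1$, and suppose that $|v|\le Nr^{1/2}$ for $t\le t_0$ and $r\le1$. Then,
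in the same region:
\begin{enumerate}[(a)]
\item $|v|\lesssim r^{-1/2}$ and $|Lw|\lesssim r^{-1}$;
\item $|u|\lesssim\min(Nr^{1/2},N^{1/2})$ and $|Lw|+|\Lb w|\lesssim N$;
\item $Y=y(\eta)+O(\min(N,r^{-1})^{3/2})$ and
$\Yb=\underline y(\xi)+O(N^{3/2})$, where $y$ and $\underline y$ have $L^2$ norm
$O(1)$ on every unit interval;
\item $|u|+|v|\lesssim N^{3/2}r+r^{1/2}$, provided $t\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow ingoing rays backwards to $r\ge1$ and outgoing rays backwards to the
axis, stopping at $t=0$ if that comes first.

Integrate $\Lb v=-\bar\mu u$ and then $\Lb Lw=b/r$. Proposition \ref{prop:ext}
and the flux bound give (a). Thus $|v|\lesssim\min(Nr^{1/2},r^{-1/2})$, and
integrating $Lu=\mu v$ gives the bound on $u$. It follows that $b/r$ has integral
$O(N)$ along any ray in the region. With \eqref{eq:axis}, this proves (b). In
particular $|m|\lesssim\min(N,r^{-1})$.

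Let $y(\eta)$ be the value of $Y$ at the point where the ingoing ray $\eta$ meets
the slice $t=\max(0,\lfloor\eta\rfloor-2)$. This point has $2\le r<3$ or $t=0$.
So Proposition \ref{prop:ext} gives the $L^2$ bound on $y$.

Next integrate the first equation in \eqref{eq:Y} from that point. The part of
the ray with radius between $1$ and $3$ contributes $O(1)$. The rest contributes
$O(N^{3/2})$ by (a) and (b), and also $O(r^{-3/2})$ by (a) and the flux bound.
The second equation in \eqref{eq:Y} is integrated in the same way. Here
$\underline y(\xi)=-y(\xi)$ for $\xi\ge0$, by \eqref{eq:axis}, and
$\underline y(\xi)=\Yb(0,-\xi)$ for $\xi<0$. This proves (c).

Finally, (d) follows by integrating $L(rv)=rY$, and then $Lu=\mu v$, from the
axis.
\end{proof}

\section{A Liouville theorem}\label{sec:liou}

In this section $M=0$, so that $\mu=(1+iw)/r$.

\begin{defi}
Let $I=(-\infty,0]$ or $I=\R$. A distributional solution of \eqref{eq:sys} on
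$I\times(0,\infty)$ is \emph{isolated} if it is Lipschitz, vanishes on the axis,
and satisfies, for some $C_0$,
\begin{equation}\label{eq:iso}
 |w|\le C_0,\qquad\int_0^\infty(|u|^2+|v|^2)\dd r\le C_0,\qquad
 r^{\frac12}|v|+r|Lw|+r^{\frac32}|Y|\le C_0 .
\end{equation}
\end{defi}

The last condition says that there is no incoming radiation. The bounds
\eqref{eq:iso} are scale invariant, and implicit constants in this section depend
only on $C_0$ unless stated otherwise. The goal of the section is the following.

\begin{thm}\label{thm:liou}
Every isolated solution on $(-\infty,0]$ has $u=v=0$.
\end{thm}

\subsection{Regularity and the self-similar region}
For an isolated solution, set
\[
 n(t)=\sup_{r>0}r^{-\frac12}|v(t,r)|,\qquad N(t)=\sup_{s\le t}n(s)<\infty .
\]

\begin{lemma}\label{lem:reg}
An isolated solution is $C^1$ for $r>0$. At all times $s\le t$,
\[
 |\partial w|\lesssim N(t),\qquad
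 |\partial u|+|\partial v|\lesssim N(t)^{\frac32},\qquad
 |u|+|v|\lesssim N(t)^{\frac32}r .
\]
\end{lemma}

\begin{proof}
The equations \eqref{eq:Y} hold in distributions. By \eqref{eq:iso}, $Lw$ and $Y$
are the integrals from infinity, along ingoing rays, of $b/r$ and of the first
right-hand side in \eqref{eq:Y}. So they are continuous up to the axis.

Each of $\Lb w$ and $\Yb$ is a bounded function of $\xi$ plus an integral along
the outgoing ray from the axis. Since $w$ and $u+v$ vanish on the axis, these two
functions of $\xi$ are given by \eqref{eq:axis}. Hence the solution is $C^1$.

Now repeat the proof of Lemma \ref{lem:axis}. Part (a) is contained in
\eqref{eq:iso}, there are no boundary terms, and $y=\underline y=0$. All the
integrals converge at infinity, so the restrictions $r\le1$ and $N\ge1$ are not
needed. We get $|\partial w|\lesssim N$, $|Y|+|\Yb|\lesssim N^{3/2}$ and
$|u|+|v|\lesssim N^{3/2}r$. The bounds on $\partial u$ and $\partial v$ follow.
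\end{proof}

Consequently, a sequence of isolated solutions with a common $C_0$ and bounded
$N$ has a subsequence converging locally uniformly to an isolated solution.

\begin{lemma}\label{lem:ss}
For an isolated solution, $q(t,\delta|t|)\to0$ as $t\to-\infty$, for every
$\delta>0$. Of the last condition in \eqref{eq:iso}, only the bound on $v$ is
needed.
\end{lemma}

\begin{proof}
In the backward cone $\xi<\eta<0$, let
\[
 \vartheta=\sqrt{\eta/\xi},\qquad
 f=\Big(\frac{1-\vartheta}{1+\vartheta}\Big)^{a},\qquad a=2C_0+3 .
\]
Then $0\le f\le1$, $Lf=af/(r\vartheta)$ and $\Lb f=-af\vartheta/r$. Since
$|\mu|\le(1+C_0)/r$,
\[
 L(f|u|^2)-\Lb(f|v|^2)=(Lf)|u|^2-(\Lb f)|v|^2+4f\Re\langle\mu v,u\rangle
 \ge\frac fr\Big(\frac{|u|^2}\vartheta+\vartheta|v|^2\Big).
\]
We integrate over the cone. The boundary terms are bounded by the charge and the
flux, so for every $\delta'>0$,
\begin{equation}\label{eq:mor}
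 \int_{-\infty}^{-1}\int_{\delta'|t|}^{(1-\delta')|t|}
 (|u|^2+|v|^2)\dd r\,\frac{\dd t}{|t|}<\infty .
\end{equation}

Next regard $q$ as a function of $(\xi,\eta)$. By \eqref{eq:flux} it decreases to
a limit as $\xi\to-\infty$. The limit does not depend on $\eta$, because
$|v|^2\lesssim1/r$. It is therefore at most the value of $q$ at $t=0$ and any
radius, so it is zero. Using $|v|^2\lesssim1/r$ again on an outgoing ray, we get
\[
 q(t,(1-\delta')|t|)\lesssim o(1)+\delta'\qquad(t\to-\infty).
\]

Let $\delta'\le\delta/4<\frac14$. By \eqref{eq:mor}, there is a time $t'$ with
$|t-t'|\le\delta|t|/4$ at which the inner integral in \eqref{eq:mor} is $o(1)$.
Then $q(t,\delta|t|)\le q(t',\delta'|t'|)\lesssim o(1)+\delta'$. Now let
$\delta'\to0$.
\end{proof}

\subsection{Non-radiating solutions}

\begin{lemma}\label{lem:NR}
If an isolated solution on $\R$ also satisfies $|u|\lesssim r^{-1/2}$ and
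$|\Lb w|\lesssim r^{-1}$, then $u=v=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: symbol bounds.} All four equations can be integrated from infinity:
\begin{equation}\label{eq:rep}
\begin{aligned}
 u&=-\int_0^\infty(\mu v)(t+s,r+s)\dd s,&
 \Lb w&=-\int_0^\infty(b/r)(t+s,r+s)\dd s,\\
 v&=-\int_0^\infty(\bar\mu u)(t-s,r+s)\dd s,&
 Lw&=\int_0^\infty(b/r)(t-s,r+s)\dd s .
\end{aligned}
\end{equation}
We claim that, for all $j\ge0$,
\begin{equation}\label{eq:symb}
 |\partial^j(u,v)|\lesssim_jr^{-\frac12-j},\qquad
 |\partial^{j+1}w|\lesssim_jr^{-1-j}.
\end{equation}
The case $j=0$ is the hypothesis. Assume \eqref{eq:symb} up to order $j$. A
derivative of $u$ of order $j+1$ that contains $L$ is given by $Lu=\mu v$. To
estimate $\Lb^{j+1}u$, differentiate \eqref{eq:rep} and use
$\Lb^{j+1}v=-\Lb^j(\bar\mu u)$. The argument for $v$ is symmetric. The bound for
$w$ then follows from \eqref{eq:rep}.

\smallskip\noindent
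\emph{Step 2: choice of scale.} Suppose that $(u,v)\ne0$. For small
$\epsilon>0$, let
\[
 R(t)=\sup\{r:\ r^{\frac12}(|u|+|v|)(t,r)\ge\epsilon\},\qquad\sup\emptyset=0 .
\]
After a time translation, $R(0)>0$. By \eqref{eq:rep} and \eqref{eq:flux},
$r^{1/2}(|u|+|v|)\lesssim q^{1/2}$, so $R$ is locally bounded. Apply Lemma
\ref{lem:ss} to the solution and to its time reversal
$(\bar v,\bar u,w)(-t,r)$. It gives $R(t)=o(|t|)$ as $|t|\to\infty$.

Choose $t_j$ at which $R(t)-|t|/j$ is at least half of its supremum. Then
$R(t)\le2R(t_j)+|t-t_j|/j$ for all $t$. Translate by $t_j$ and rescale by
$R(t_j)$. By \eqref{eq:symb}, a subsequence converges on $r>0$ to a smooth
solution, still denoted $(u,v,w)$. It satisfies \eqref{eq:rep}, \eqref{eq:symb}
and $|w|\le C_0$. It is nonzero at $(t,r)=(0,1)$, and
\begin{equation}\label{eq:small}
 |u|+|v|\le\epsilon r^{-\frac12}\qquad(t\in\R,\ r\ge2).
\end{equation}

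\smallskip\noindent
\emph{Step 3: the limit is static.} Fix an integer $k\ge4(1+C_0)$, and set
\[
 M_j(r)=\sup_t\big(|\partial_t^ju|+|\partial_t^jv|\big),\qquad
 W_j(r)=\sup_t|\partial_t^jw|,\qquad X=\sup_{r\ge2}r^{k+\frac12}M_k(r).
\]
By \eqref{eq:symb}, $X$ is finite. We use Kolmogorov's inequality \cite{Ko} for
bounded functions on $\R$:
\[
 \|h^{(j)}\|_\infty\lesssim_k\|h\|_\infty^{1-j/k}\|h^{(k)}\|_\infty^{j/k},
 \qquad0\le j\le k .
\]
It gives $|\partial_t^kb|\lesssim_kM_0M_k$. By \eqref{eq:rep},
\[
 \partial_tw=\frac12\int_0^\infty\frac{b(t-s,r+s)-b(t+s,r+s)}{r+s}\dd s .
\]
The mean value theorem and \eqref{eq:small} then give, for $r\ge2$,
\[
 W_k(r)\lesssim_k\int_r^\infty M_0M_k\dd r'\lesssim\epsilon Xr^{-k}.
\]
Hence, for $1\le j\le k$,
\[
 W_jM_{k-j}\lesssim_k(W_0M_k)^{1-\frac jk}(W_kM_0)^{\frac jk}
 \lesssim\epsilon^{\frac2k}Xr^{-k-\frac12}.
\]
Differentiating the formulas for $u$ and $v$ in \eqref{eq:rep}, we get
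\[
 M_k(r)\le\int_r^\infty\Big(2(1+C_0)M_k+C_k\sum_{j=1}^kW_jM_{k-j}\Big)
 \frac{\dd r'}{r'} .
\]
Thus $X\le(\frac12+C_k'\epsilon^{2/k})X$. If $\epsilon$ was chosen small enough,
then $X=0$. So for $r\ge2$ the functions $u,v,w$ are bounded polynomials in $t$,
and therefore independent of $t$.

Now compare the solution with any of its time translates. The differences of
$u,v,w,Lw,\Lb w$ vanish for $r\ge2$. They satisfy linear transport equations
along null rays, with coefficients that are bounded on each set $r\ge r_0>0$.
Gr\"onwall's inequality in $r$, applied to the supremum in $t$, shows that they
vanish for all $r>0$.

\smallskip\noindent
\emph{Step 4: there are no static solutions.} We now have $u'=\mu v$ and
$v'=\bar\mu u$, so
\[
 b'=\frac{|u|^2+|v|^2}r\ge\frac{2|b|}r .
\]
Since $b\to0$ at infinity and $(u,v)\neq0$, we have $b\le0$ and $b\not\equiv0$.
Then $r^2|b|$ is nonincreasing, so $|b|\ge cr^{-2}$ for small $r$, with $c>0$.
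This contradicts $|b|\lesssim r^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:liou}}
If $N(t)=0$ for some $t$, then the charge vanishes at that time by Lemma
\ref{lem:reg}, and hence at all times. So assume that $N>0$ everywhere.

\smallskip\noindent
\emph{Step 1: an eternal solution.} Call $t$ a \emph{record} if
$n(t)>N(t)/2$. There are records tending to $-\infty$. At a record there is an
$r$ with $|v(t,r)|>N(t)r^{1/2}/2$. By \eqref{eq:iso} and Lemma \ref{lem:reg},
this forces $r\approx N(t)^{-1}$ and $q(t,r)\gtrsim1$. Lemma \ref{lem:ss} then
shows that $N(t)|t|\to\infty$ along records as $t\to-\infty$.

Given $K\ge1$, start from a record $s\le-K$ with $N(s)|s|\ge4K$. If
$N(s+K/N(s))>4N(s)$, there is a record $s'\in(s,s+K/N(s)]$ with $N(s')>2N(s)$,
and we repeat the test at $s'$. All the times involved are at most
$s+2K/N(s)\le s/2$. Since $N$ is bounded, the process stops. We obtain records
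$t_K\to-\infty$ with
\[
 N\big(t_K+K/N(t_K)\big)\le4N(t_K).
\]
Translate by $t_K$ and rescale so that $N(t_K)$ becomes $1$. A subsequence
converges to an isolated solution on $\R$ with $v\neq0$.

This limit radiates no charge. Indeed, before rescaling, integration along
outgoing rays gives
\[
 |u(\xi,\eta)-u(\xi,0)|\lesssim r^{-\frac12}\qquad(\xi<\eta<0),
\]
and $u(\cdot,0)\in L^2(\dd\xi)$ by the flux bound. Since $t_K\to-\infty$ and
$N(t_K)|t_K|\to\infty$, the rescaled functions $u(\cdot,0)$ tend to zero in
$L^2_{\rm loc}$. So the limit, which we again call $(u,v,w)$, satisfies
$|u|\lesssim r^{-1/2}$.

\smallskip\noindent
\emph{Step 2: the energy.} We now have $|b|/r\lesssim r^{-2}$. Hence
\[
 \Lb w=G(\xi)+O(r^{-1})
\]
for some function $G$. Also $|\partial_tv|\lesssim\langle r\rangle^{-3/2}$ and
$|Lw|\lesssim\langle r\rangle^{-1}$. The energy on outgoing rays,
\[
 E(\xi)=\int_\xi^\infty\big(e_v+\tfrac12(Lw)^2\big)\dd\eta,
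\]
is therefore bounded. Integrate \eqref{eq:energy} between two outgoing rays. The
axis contributes nothing, by \eqref{eq:axis}. At infinity $e_u\to0$, because
$\partial_tu$ is bounded and $u\to0$. Thus
\begin{equation}\label{eq:bondi}
 E(\xi_2)-E(\xi_1)=-\frac12\int_{\xi_1}^{\xi_2}G^2\dd\xi .
\end{equation}

In particular $G\in L^2(\R)$. So every limit of time translates by
$t_j\to\pm\infty$ satisfies the hypotheses of Lemma \ref{lem:NR}, and has
$u=v=0$. Since $Lw$ is the integral of $b/r$ along ingoing rays, dominated
convergence gives $E(\xi)\to0$ as $\xi\to\pm\infty$. By \eqref{eq:bondi}, $G=0$.
Lemma \ref{lem:NR} now applies to $(u,v,w)$ itself, and contradicts $v\ne0$.
\qed

\section{Uniform bounds}\label{sec:bounds}

We return to the solution of \eqref{dkg}, so that $M=1$.

\begin{prop}\label{prop:N}
We have $|v|\lesssim r^{1/2}$ for $r\le1$ and $0\le t<T_*$.
\end{prop}

\begin{proof}
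Suppose not. Then there are points $(t_k,r_k)$ and numbers $N_k\to\infty$ with
\[
 N_k=r_k^{-\frac12}|v(t_k,r_k)|=\sup_{t\le t_k,\ r\le1}r^{-\frac12}|v| .
\]
The times $t_k$ are bounded away from zero. Parts (a) and (d) of Lemma
\ref{lem:axis} give $r_k\approx N_k^{-1}$. Consider
\[
 (u_k,v_k,w_k)(t,r)=\big(N_k^{-\frac12}u,\ N_k^{-\frac12}v,\ w\big)
 \Big(t_k+\frac t{N_k},\frac r{N_k}\Big),\qquad t\le0 .
\]
These solve \eqref{eq:sys} with $M=1/N_k$. The rescaled versions of $y$ and
$\underline y$ are $O(N_k^{-1})$ in $L^2_{\rm loc}$. By Lemma \ref{lem:axis}, the
sequence is bounded and equicontinuous on compact subsets of $\{t\le0,\ r>0\}$.

Any limit solves \eqref{eq:sys} with $M=0$. It satisfies \eqref{eq:iso}, by
\eqref{eq:wbound}, conservation of charge, and parts (a) and (c) of the lemma. By
(b), (c) and (d), it has $|u|+|v|+|w|\lesssim r$ and bounded
$Y,\Yb,\partial w$. So it is Lipschitz, and hence isolated. But $v\neq0$, which
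contradicts Theorem \ref{thm:liou}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
Lemma \ref{lem:axis} now holds with $N\approx1$. Continue along outgoing rays to
$r\ge1$ and use the flux bound. We obtain
\begin{equation}\label{eq:out}
 |w|\lesssim\min(r,1),\qquad|u|\lesssim\langle r\rangle^{\frac12},\qquad
 |\partial w|\lesssim\log^{\frac12}(2+r).
\end{equation}
This proves the assertions about $\phi$ on $[0,T_*)$.

By \eqref{eq:Y2} and Lemma \ref{lem:axis}(c), $\partial(u+v)$ is bounded in
$L^2(0,1)$. By \eqref{eq:sys},
\[
 \partial_r\big(r(u-v)\big)=-r(\partial_t+im)(u+v).
\]
Hardy's inequalities then bound $(u,v)/r$ and $\partial(u,v)$ in $L^2(0,1)$. For
$1\le r\le R$, \eqref{eq:Y} and \eqref{eq:out} give $|L\Yb|\lesssim R^{1/2}$.
Together with Proposition \ref{prop:ext}, this shows that
\begin{equation}\label{eq:locH1}
 \|(u,v)/r\|_{L^2(0,\infty)}\lesssim1,\qquad
 \|\partial(u,v)\|_{L^2(0,R)}\lesssim R^2\qquad(R\ge1).
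\end{equation}
This is the local $H^1$ bound for $\psi$.

Suppose finally that $T_*<\infty$. We have $|\phi|\lesssim1$ and
$|\nabla\phi|\lesssim1+r^{-1}$. By Hardy's and Gr\"onwall's inequalities, $\psi$
stays bounded in $H^1(\R^3)$. Next,
\[
 \|\phi\psi\|_{H^2}\lesssim\|\psi\|_{H^2}+\|\nabla^2\phi\|_{L^3}\|\psi\|_{L^6},
 \qquad
 \|\langle\psi,\gamma^0\psi\rangle\|_{H^{3/2}}
 \lesssim\|\psi\|_{H^1}\|\psi\|_{H^2}.
\]
So $\|\psi\|_{H^2}+\|\partial\phi\|_{H^{3/2}}$ satisfies a linear Gr\"onwall
inequality, and $\psi$ is bounded. Moser's estimates then bound
$\|\psi\|_{H^k}+\|\partial\phi\|_{H^{k-1}}$ for every $k$. Thus the solution
extends past $T_*$, a contradiction.
\end{proof}

The next section needs a slightly better bound on $Lw$.

\begin{lemma}\label{lem:Lw}
For $r\ge1$ we have $|Lw|\lesssim r^{-2/3}$. Hence $|L\mu|\lesssim r^{-5/3}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the part of an ingoing ray with $R\le r\le2R$, where $R\ge1$. For
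$0<\ell\le1$, Taylor's formula along outgoing rays gives
\[
 \ell\,|Lu(t,r)|\le|u(t,r)|+|u(t+\ell,r+\ell)|
 +\ell^{\frac32}\Big(\int_0^\ell|L^2u(t+s,r+s)|^2\dd s\Big)^{\frac12}.
\]
By Proposition \ref{prop:ext}, $L^2u=L(\mu v)$ is bounded in $L^2(r\ge1)$ at each
time. Also $\Gamma$ has duration $O(R)$, and $|\mu|\gtrsim1$. Hence
\[
 \|v\|_{L^2(\Gamma)}\lesssim\ell^{-1}+(\ell R)^{\frac12}.
\]
Take $\ell=R^{-1/3}$. Then $\int_\Gamma|b|/r\lesssim R^{-2/3}$, and we sum over
dyadic $R$ in \eqref{eq:Lw}.
\end{proof}

\section{Modified scattering}\label{sec:scatt}

In this section a \emph{field} is a map $U=(U_1,U_2):\R_t\times\R_r\to\C^2\times\C^2$.
We write $\|U\|$ for its $L^2(\dd r)$ norm at time $t$. For fields, the symbols
$O(t^{-a})$ and $o(1)$ refer to this norm. For $\rho^\pm\in L^2((0,1);\C^2)$,
extended by zero, define
\[
 \Rad[\rho]=t^{-\frac12}\sum_\pm e^{\pm i(\Lambda-\Theta)}
 \Big(\sqrt{\tfrac{1+\nu}2}\,\rho^\pm(\nu),\
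 \mp\sqrt{\tfrac{1-\nu}2}\,\rho^\pm(\nu)\Big).
\]
We say that $U$ \emph{scatters} if $U=\Rad[\rho]+o(1)$ for some $\rho$. Our goal
is the following.

\begin{prop}\label{prop:scatt}
There is a unique $\rho=(\rho^+,\rho^-)$ such that
$\|(u,v)-\Rad[\rho]\|_{L^2(r\ge\delta t)}\to0$ for every $\delta>0$.
\end{prop}

\subsection{The comparison equation}
Fix $0<\delta<\frac1{10}$. Constants may now depend on $\delta$. Multiply
$(1+iw)/r$ by smooth cutoffs in $\nu$ and $t$ to obtain a function $p$ on $\R^2$.
We arrange that $p=(1+iw)/r$ for $\nu\ge\delta$ and $t\ge2$, and that $p=0$ if
$t\le1$ or $\nu\le\delta/2$. By \eqref{eq:out} and Lemma \ref{lem:Lw},
\begin{equation}\label{eq:p}
 |p|\lesssim\langle t\rangle^{-1},\qquad
 |Lp|\lesssim\langle t\rangle^{-\frac53},\qquad
 |\Lb p|\lesssim\langle t\rangle^{-1}\log(2+|t|).
\end{equation}
For the rest of this section we redefine $\mu=-i+p$, and set
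\[
 \D U=(LU_1-\mu U_2,\ \Lb U_2+\bar\mu U_1).
\]
We have
$\frac{\dd}{\dd t}\langle U,U'\rangle=\langle\D U,U'\rangle+\langle U,\D U'\rangle$.
So the equation $\D\Psi=0$ generates a unitary flow on $L^2(\R)$, and
$|\frac{\dd}{\dd t}\|U\||\le\|\D U\|$.

Let $D=-iL$. If $g(\kappa)=\int k(s)e^{i\kappa s}\dd s$, define
\[
 g(D)U(t,r)=\int k(s)\,U(t+s,r+s)\dd s .
\]
Our kernels $k$ are rapidly decreasing, apart from a possible Dirac mass at $0$.
So $g(D)$ is bounded on $L^\infty_tL^2_r$, and it commutes with $L$ and $\Lb$. By
\eqref{eq:p},
\begin{equation}\label{eq:comm}
 \D g(D)U=g(D)\D U+O(t^{-\frac53})\qquad\text{for }U\in L^\infty_tL^2_r .
\end{equation}
Similarly, commuting $g(D)$ with a smooth cutoff in $\nu$ gains a factor
$t^{-1}$. A wave with velocity $\nu$ has frequency $\kappa=\pm\theta(\nu)$, so
these operators localize the velocity.

\subsection{Approximate solutions}
Fix a compact interval $J\subset(0,1)$ and work in the sector $\nu\in J$, for
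large $t$. In the coordinates $(\xi,\theta)$,
\[
 \Lambda=\frac\xi\theta,\qquad L=-\frac{\theta^3}\xi\partial_\theta,\qquad
 \Lb+\theta^{-2}L=2\partial_\xi .
\]
We smooth the potential along outgoing rays. Take $k_0\in C_c^\infty(0,1)$ with
integral one, and put
\[
 \phi^\flat(t,r)=\int k_0(s)\,\phi\big(t+s\xi^{\frac35},r+s\xi^{\frac35}\big)\dd s,
 \qquad
 \Theta^\flat(\xi,\theta)=\frac1\theta\int_1^\xi\phi^\flat(\xi',\theta)\dd\xi'.
\]
By Lemma \ref{lem:Lw}, $|\phi-\phi^\flat|\lesssim t^{-16/15}$,
$|L\phi^\flat|\lesssim t^{-5/3}$ and $|L^2\phi^\flat|\lesssim t^{-34/15}$. So
$\Theta-\Theta^\flat$ converges uniformly to a function of $\nu$, and
\begin{equation}\label{eq:Theta}
 |\partial_\theta\Theta^\flat|\lesssim t^{\frac13},\qquad |\partial_\theta^2\Theta^\flat|\lesssim t^{\frac{11}{15}},\qquad
 |\partial_r\Theta^\flat|\lesssim t^{-\frac23}.
\end{equation}

Clearly $\|\Rad[\rho]\|^2\le2\|\rho\|_{L^2}^2$. We also have
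\begin{equation}\label{eq:iso2}
 \lim_{t\to\infty}\|\Rad[\rho]\|^2=\|\rho^+\|_{L^2}^2+\|\rho^-\|_{L^2}^2 .
\end{equation}
To see this, replace $\Theta$ by $\Theta^\flat$ in the cross term, and
approximate the amplitude by a function in $C_c^\infty(0,1)$. Integrating by
parts against $e^{2i\Lambda}$ and using \eqref{eq:Theta} gives $O(t^{-2/3})$. By
\eqref{eq:iso2}, the set of scattering fields is closed for the seminorm
$\limsup_{t\to\infty}\|\cdot\|$.

\begin{lemma}\label{lem:WKB}
Let $J\subset(\delta,1)$, and let $a\in H^2$ be supported in $\theta(J)$. Set
\[
 A=\xi^{-\frac12}e^{\mp i\Theta^\flat}a(\theta),\qquad
 A'=-\frac i\theta L\Big(\frac A\theta\Big),\qquad
 \Psi_a=e^{\pm i\Lambda}\Big(\mp\frac{i\mu}\theta A+A',\ A\Big).
\]
Then
\begin{gather*}
 \|\D\Psi_a\|\lesssim t^{-\frac{16}{15}}\|a\|_{L^2}+t^{-\frac53}\|a'\|_{L^2}
 +t^{-2}\|a''\|_{L^2},\\
 \|\Psi_a-e^{\pm i\Lambda}(\mp A/\theta,A)\|
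 \lesssim t^{-\frac23}\|a\|_{L^2}+t^{-1}\|a'\|_{L^2}.
\end{gather*}
In particular, $\Psi_a$ scatters.
\end{lemma}

\begin{proof}
Since $\theta^{-1}L\theta^{-1}=1/\xi$, we have
\[
 \Lb A+iA'=2\partial_\xi A+\frac A\xi=\mp\frac{2i\phi^\flat}\theta A .
\]
A direct computation then gives
\[
 e^{\mp i\Lambda}\D\Psi_a=\Big(\mp iL\big(\tfrac{pA}\theta\big)+LA',\
 \pm\tfrac i\theta\big(1-|\mu|^2-2\phi^\flat\big)A+\bar pA'\Big).
\]
In the sector, $1-|\mu|^2=2\phi+O(t^{-2})$. Both estimates now follow from
\eqref{eq:p} and \eqref{eq:Theta}.
\end{proof}

\subsection{Scattering for the comparison equation}

\begin{lemma}\label{lem:comp}
Let $\Psi$ be an $L^2$ solution of $\D\Psi=0$, and let $g\in C_c^\infty$ be
supported in $|\kappa|<\theta(\delta)$. Then $g(D)\Psi$ scatters.
\end{lemma}

\begin{proof}
By density, we may assume that $\Psi$ is smooth and supported in
$|r|\le C+|t|$.

\smallskip\noindent
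\emph{Step 1: no charge travels at the speed of light.} Let $g_0\in C_c^\infty$
equal $1$ near $0$. For small $\lambda$, put $V=g_0(D/\lambda)\Psi$ and
$T=\lambda^{-2}$. Commuting the equation with $\Lb$ and using \eqref{eq:p} gives
$\|\Lb\Psi\|\lesssim\log^2(2+|t|)$. The equation also gives
\[
 \Psi_2=iL\Psi_1+O(t^{-1}),\qquad\Psi_1=-L\Lb\Psi_1+O(t^{-\frac12}).
\]
The kernel of $Lg_0(D/\lambda)$ has $L^1$ norm $O(\lambda)$. Hence
$\|V(T)\|\lesssim\lambda\log^2T$. As in \eqref{eq:comm},
$\|\D V\|\lesssim\lambda^{-1}t^{-5/3}$ for $t\ge T$. Therefore
\[
 \sup_{t\ge T}\|V(t)\|\lesssim\lambda^{\frac13}.
\]
So it suffices to treat $g$ with compact support in $\pm(0,\theta(\delta))$, for
one choice of sign. We do so from now on, and put $V=g(D)\Psi$.

\smallskip\noindent
\emph{Step 2: a substitute for the boosts.} Let $h=h(D)$, where
$h\in C_c^\infty$ equals $1/(i\kappa)$ near $\supp g$. Set
\[
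 Z=\eta V+\xi h^2V-2(hV_1,0).
\]
By \eqref{eq:comm} and the support of $\Psi$, both $\eta\D V$ and
$\xi\D(h^2V)$ are $O(t^{-2/3})$. Also
$hV_1=Lh^2V_1=\mu h^2V_2+O(t^{-5/3})$. Hence
\[
 \D Z=\big(0,\ 2h^2V_2-2\bar\mu hV_1\big)+O(t^{-\frac23})
 =\big(0,\ 2(1-|\mu|^2)h^2V_2\big)+O(t^{-\frac23})=O(t^{-\frac23}).
\]
Thus $Z=O(t^{1/3})$. Use this with $\kappa^2g$ in place of $g$, take the second
component, and divide by $t$. We get
\begin{equation}\label{eq:J}
 \varpi(\nu,D)V_2=O(t^{-\frac23}),\qquad
 \varpi(\nu,\kappa)=(1+\nu)\kappa^2-(1-\nu).
\end{equation}
Here and below, functions of $\nu$ act to the left of functions of $D$.

For fixed support, the constant in \eqref{eq:J} is bounded by finitely many
derivatives of $g$. Let $c(\nu,\kappa)$ be bounded together with all its
$\kappa$-derivatives, for $\kappa$ near $\supp g$. Expand $c$ in a Fourier series
in $\kappa$, and apply \eqref{eq:J} to each $e^{ij\kappa}g$. This shows that
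\eqref{eq:J} remains true with $c\varpi$ in place of $\varpi$.

Choose $\chi\in C_c^\infty(\delta,1)$ equal to $1$ near
$\{\nu:\pm\theta(\nu)\in\supp g\}$. The symbols $1-\chi$,
$\chi\,(\kappa\mp\theta)$ and $\kappa^{-1}\mp\chi/\theta$ are all of the form
$c\varpi$. Moreover
\[
 V_1=\mu hV_2+O(t^{-\frac53})=-D^{-1}V_2+O(t^{-1}).
\]
Therefore, modulo $O(t^{-2/3})$,
\begin{equation}\label{eq:pol}
 V\equiv\chi\cdot(\mp V_2/\theta,\ V_2),\qquad
 \chi LV_2\equiv\pm i\theta\chi V_2,\qquad
 \chi\Lb V_2\equiv-i\chi V_1\equiv\pm i\theta^{-1}\chi V_2 .
\end{equation}
For the last relation we used $(1-\chi)V_2\equiv0$. It follows that
$\partial_r(e^{\mp i\Lambda}\chi V_2)=O(t^{-2/3})$.

\smallskip\noindent
\emph{Step 3: matching.} Let $J\subset(\delta,1)$ contain $\supp\chi$ in its
interior. At a large time $T$, write
\[
 \chi V_2=\xi^{-\frac12}e^{\pm i(\Lambda-\Theta^\flat)}a_T(\theta).
\]
By Step 2 and \eqref{eq:Theta}, $\|a_T\|_{L^2}\lesssim1$ and
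$\|a_T'\|_{L^2}\lesssim T^{1/3}$. Let $a$ be the mollification of $a_T$ at scale
$T^{-2/5}$. Then
\[
 \|a-a_T\|_{L^2}\lesssim T^{-\frac1{15}},\qquad
 \|a'\|_{L^2}\lesssim T^{\frac13},\qquad
 \|a''\|_{L^2}\lesssim T^{\frac{11}{15}}.
\]
By \eqref{eq:pol}, \eqref{eq:comm} and Lemma \ref{lem:WKB},
\[
 \sup_{t\ge T}\|V-\Psi_a\|\le\|(V-\Psi_a)(T)\|
 +\int_T^\infty\big(\|\D V\|+\|\D\Psi_a\|\big)\dd t\lesssim T^{-\frac1{15}}.
\]
Each $\Psi_a$ scatters and $T$ is arbitrary, so $V$ scatters.
\end{proof}

\subsection{Propagation estimates}

\begin{lemma}\label{lem:prop}
Suppose that $\|U\|+\|\D U\|\le1$ for all $t$, and that $\D U=0$ for $t\ge3$ and
$\nu>2\delta$. Let $\beta\in C_c^\infty$ be real and supported in
$[\nu_1,\nu_2]$, where $2\delta<\nu_1<1$. Put
$\alpha(\nu)=\int_0^\nu\beta^2$. Let $V=g(D)U$, where one of the following holds:
\begin{enumerate}[(a)]
\item $\nu_2<1$, and $g\in C_c^\infty$ is supported in $|\kappa|<\theta(\nu_2)$;
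\item $1-g\in C_c^\infty$, and $g$ is supported in $|\kappa|>\theta(\nu_1)$.
\end{enumerate}
Then
\[
 \int_4^\infty\|\beta V\|^2\,\frac{\dd t}t\lesssim1,
\]
and $\int\alpha|V|^2\dd r$ converges as $t\to\infty$.
\end{lemma}

\begin{proof}
On the support of $\alpha$, the field $g(D)\D U$ decays faster than any power of
$t$. So \eqref{eq:comm} gives
\begin{equation}\label{eq:dalpha}
 \frac{\dd}{\dd t}\int\alpha|V|^2\dd r
 =\int\frac{(1+\nu)\beta^2}t\Big(\frac{1-\nu}{1+\nu}|V_1|^2-|V_2|^2\Big)\dd r
 +O(t^{-\frac53}).
\end{equation}
Let $\zeta_T(t)$ equal $1$ on $[4,T]$, be supported in $[3,2T]$, and satisfy
$|\zeta_T'|\lesssim1/t$. Set $f=\zeta_T\beta\sqrt{(1+\nu)/t}$. Integrating
\eqref{eq:dalpha} against $\zeta_T^2$ gives
\begin{equation}\label{eq:dalpha2}
 \Big|\iint f^2\Big(\frac{1-\nu}{1+\nu}|V_1|^2-|V_2|^2\Big)\dd r\dd t\Big|
 \lesssim1 .
\end{equation}

Consider case (a). The equation gives $V_2=-DV_1+O(t^{-1})$ on $\supp\beta$. We
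can write $DV_1=h(D)V_1$, with $h\in C_c^\infty$ and
$\sup|h|=\kappa_*<\theta(\nu_2)$. The commutator $[h(D),f]V_1$ is
$O(\langle t\rangle^{-3/2})$. Plancherel's theorem along outgoing rays therefore
gives
\[
 \|fV_2\|_{L^2_{t,r}}\le\kappa_*\|fV_1\|_{L^2_{t,r}}+C .
\]
On $\supp\beta$ we have $(1-\nu)/(1+\nu)\ge\theta(\nu_2)^2>\kappa_*^2$. So
\eqref{eq:dalpha2} bounds $\|fV\|_{L^2_{t,r}}$ uniformly in $T$.

In case (b), $V_1=-h(D)V_2+O(t^{-1})$ on $\supp\beta$. Here $h$ is smooth, equals
$1/\kappa$ on $\supp g$, and satisfies $\sup|h|<1/\theta(\nu_1)$. Its kernel is
bounded and rapidly decreasing. Since $(1-\nu)/(1+\nu)\le\theta(\nu_1)^2$ on
$\supp\beta$, the same argument applies with the two components exchanged.

In both cases the right-hand side of \eqref{eq:dalpha} is now integrable, which
gives the convergence.
\end{proof}

\subsection{Proof of Proposition \ref{prop:scatt} and Theorem \ref{thm:AC}}
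Multiply $(u,v)$ by smooth cutoffs in $\nu$ and $t$ to obtain a field $U$. We
arrange that $U=(u,v)$ for $\nu\ge2\delta$ and $t\ge3$, and that $U=0$ if
$\nu\le\delta$ or $t\le2$. A constant multiple of $U$ satisfies the hypotheses of
Lemma \ref{lem:prop}. Choose real functions $g,\tilde g\in C_c^\infty$ with
\begin{gather*}
 g=1\text{ for }|\kappa|\le\theta(7\delta),\qquad
 g=0\text{ for }|\kappa|\ge\theta(6\delta),\\
 \tilde g=1\text{ for }|\kappa|\le\theta(6\delta),\qquad
 \tilde g=0\text{ for }|\kappa|\ge\theta(5\delta).
\end{gather*}

\smallskip\noindent
\emph{The slow part.} Let $V=U-g(D)U$. Apply Lemma \ref{lem:prop}(b) with
$\beta=1$ on $[8\delta,3]$. It shows that $\|V\|_{L^2(8\delta\le\nu\le3)}\to0$
along a sequence of times. Since $g(D)$ preserves $\xi$, finite speed of
propagation gives $\|V\|_{L^2(\nu\ge3)}\to0$.

Now apply the lemma with $\beta\ne0$ supported in $[8\delta,9\delta]$. The limit
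of $\int\alpha|V|^2\dd r$ exists, so it must be zero. Hence
\begin{equation}\label{eq:slow}
 \|U-g(D)U\|_{L^2(\nu\ge9\delta)}\to0 .
\end{equation}

\smallskip\noindent
\emph{The fast part.} Let $\chi(\nu)$ vanish for $\nu\le3\delta$ and equal $1$
for $\nu\ge4\delta$. Put $V=\chi g(D)U$. Then
\[
 \D V=W+O(t^{-\frac53}),\qquad
 W=\operatorname{diag}(L\chi,\Lb\chi)\,g(D)U=O(t^{-1}).
\]
Since $\tilde gg=g$, we have $W=\tilde g(D)W+O(t^{-2})$.

Let $\Psi$ solve $\D\Psi=0$ with $\|\Psi\|=1$. Over a time interval $[T_1,T_2]$,
moving $\tilde g(D)$ from $W$ to $\Psi$ creates boundary errors of size
$O(T_1^{-1})$. Therefore
\[
 \langle V,\Psi\rangle\Big|_{T_1}^{T_2}
 =\int_{T_1}^{T_2}\langle W,\tilde g(D)\Psi\rangle\dd t+O(T_1^{-\frac23}).
\]
Take $\beta=1$ on $[3\delta,4\delta]$, supported in
$[\frac52\delta,\frac92\delta]$. By Lemma \ref{lem:prop}(a) applied to $\Psi$,
the integral is at most
\[
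 C\Big(\int_{T_1}^\infty\|\beta g(D)U\|^2\,\frac{\dd t}t\Big)^{\frac12}.
\]
By the same lemma applied to $U$, this tends to zero as $T_1\to\infty$. The
convergence is uniform in $\Psi$.

So $V(t)$, pulled back by the unitary flow of $\D$, is Cauchy in $L^2$. That is,
$V=\Psi_\infty+o(1)$ for some solution of $\D\Psi_\infty=0$. It follows that
\[
 V=\tilde g(D)V+o(1)=\tilde g(D)\Psi_\infty+o(1),
\]
and $V$ scatters by Lemma \ref{lem:comp}.

\smallskip\noindent
\emph{Conclusion.} Together with \eqref{eq:slow}, this gives a profile
$\rho_\delta$ such that $(u,v)=\Rad[\rho_\delta]+o(1)$ on $\nu\ge9\delta$. By
\eqref{eq:iso2}, its restriction to $(9\delta,1)$ is unique and has squared norm
at most $Q$. Letting $\delta\to0$ proves Proposition \ref{prop:scatt}.

Rewritten in terms of $\psi$, the proposition is \eqref{eq:AC}, with
$|\rho_\infty^\pm|^2=|\rho^\pm|^2/(2\nu^2)$. The algebraic condition on
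$\rho_\infty^\pm$ is the relation $v=\mp\theta u$ between the components of each
term of $\Rad[\rho]$. Finally, the norm of $\Rad[\rho]$ on $r\le\delta t$ tends
to zero with $\delta$, uniformly in $t$. So the two terms in \eqref{eq:AC} are
asymptotically orthogonal, and \eqref{eq:iso2} gives the charge identity. \qed

\section{The wave profile}\label{sec:wave}

We now prove Theorem \ref{thm:wave}. Here $\mu$ has its original meaning.

\subsection{The asymptotic formula}
For $0\le\xi\le\eta$, let $\Omega(\xi,\eta)=\{\xi'<\xi,\ \eta'>\eta,\ t'\ge0\}$.
Integrate \eqref{eq:Lw} along an outgoing ray and use Lemma \ref{lem:wedge}. The
limit $F(\xi)=\lim_{\eta\to\infty}w(\xi,\eta)$ exists and is bounded, and
\begin{equation}\label{eq:F}
 w(\xi,\eta)=F(\xi)-\frac14\iint_{\Omega(\xi,\eta)}\frac br\dd\xi'\dd\eta'
 +O(\langle\eta\rangle^{-1}).
\end{equation}

When $\Rad[\rho]$ is inserted into $\Re\langle u,v\rangle$, the cross terms
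cancel. So Proposition \ref{prop:scatt} gives
\[
 \|b-b_\infty\|_{L^1(r\ge\delta t)}\to0,\qquad b_\infty=t^{-1}\nu B(\nu),
\]
where $B$ is extended by zero for $\nu\ge1$. Integrating first along the rays of
constant $\nu'$, we find
\[
 \frac14\iint_{\Omega(\xi,\eta)}\frac{b_\infty}r\dd\xi'\dd\eta'
 =I(\nu):=\int_\nu^1(\artanh\nu'-\artanh\nu)B(\nu')\dd\nu'.
\]
This integral converges absolutely, also for $\nu=0$.

We claim that, for each $\delta>0$,
\begin{equation}\label{eq:bconv}
 \iint_{\Omega(\xi,\xi)\cap\{r\ge\delta\xi\}}\frac{|b-b_\infty|}r
 \dd\xi'\dd\eta'\longrightarrow0\qquad(\xi\to\infty).
\end{equation}
Let $K$ be large. On the part where $t'\ge\xi/K$ and $\eta'\le K\xi$, the claim
follows from the $L^1$ convergence above. On the rest, the contribution of
$b_\infty$ tends to zero as $K\to\infty$, by absolute convergence and scaling.
The contribution of $b$ is estimated in three pieces.
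\begin{itemize}
\item Where $t'\le\xi/K$, it is $O((\delta K)^{-1})$ by conservation of charge.
\item Where $\eta'\ge K\xi$ and $|\xi'|\le\xi$, the flux bounds give
\[
 \iint\frac{|u||v|}r\lesssim\Big(\iint|v|^2\Big)^{\frac12}
 \Big(\iint\frac{|u|^2}{\eta'^2}\Big)^{\frac12}\lesssim K^{-\frac12}.
\]
\item Where $\xi'<-\xi$, Lemma \ref{lem:wedge} bounds it by
$\pi q|_{t=0,\,r=\xi}$, which tends to zero.
\end{itemize}
This proves \eqref{eq:bconv}.

Set $S=F-I(0)$. By \eqref{eq:F} and \eqref{eq:bconv},
\[
 w=S(\xi)+I(0)-I(\nu)+o(1),
\]
locally uniformly in $0<\nu<1$. Since
$I(0)-I(\nu)=r\phi_\infty(\nu)/\Lambda$, this is the required expansion.

Next take $\eta=\xi$ in \eqref{eq:F}, where $w=0$. We obtain
\[
 S(\xi)=\frac14\iint_{\Omega(\xi,\xi)}\frac{b-b_\infty}r\dd\xi'\dd\eta'+o(1).
\]
By \eqref{eq:bconv}, only the region $r\le\delta\xi$ matters. There the
contribution of $b_\infty$ tends to zero with $\delta$. By Lemma \ref{lem:wedge},
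the contribution of $b$ is at most $\pi/4$ times the integral of $|u|^2+|v|^2$
over $r\le2\delta\xi$ at time $\xi$. As $\xi\to\infty$ and then $\delta\to0$,
that integral tends to $\mathcal Q_b/(2\pi)$. Hence
$\limsup|S|\le\mathcal Q_b/8$.

\subsection{The radiated energy}
Let $Z(t)=\|\partial_t(u,v)\|_{L^2(0,\infty)}$. Differentiating \eqref{eq:sys} in
time gives
\[
 \frac{\dd}{\dd t}Z^2\lesssim\int_0^\infty\frac{|\partial_tw|}r
 \big(|v||\partial_tu|+|u||\partial_tv|\big)\dd r .
\]
Split the integral at $r=R\ge2$. By \eqref{eq:out} and \eqref{eq:locH1}, it is at
most $C(R^2+Z/R)\log R$. On $[0,T]$, with $T$ large, take $R=T^{1/4}$. This gives
$Z(T)\lesssim T^{3/4}\log T\lesssim T^{4/5}$. By \eqref{eq:energy},
\[
 \int_0^\infty|\partial w(T,r)|^2\dd r\lesssim1+Z(T)\lesssim T^{\frac45}.
\]

Finally, for any $\eta\ge\xi+2$,
\[
 S'(\xi)=\frac12\Lb w(\xi,\eta)+\frac14\int_\eta^\infty\frac br\dd\eta'.
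\]
We use this on the slice $t=2T$, for $0\le\xi\le T$. By the flux bounds, the
squared $L^2(\dd\xi)$ norm of the last term is at most
\[
 C\iint_{\eta'\ge3T}\frac{|u|^2}{\eta'^2}\dd\xi\dd\eta'\lesssim T^{-1}.
\]
Therefore $\int_0^T|S'|^2\lesssim T^{4/5}$, which completes the proof of Theorem
\ref{thm:wave}. \qed

\end{document}
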